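# Packing numbers of ruled manifolds in higher dimensions, and packing stability for all closed symplectic manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Buse and Pinsonnault computed the packing numbers of rational ruled 4-manifolds by equal balls. In every dimension $2n\ge6$ we solve the packing problem, for balls of arbitrary sizes, in all products of spheres, in many twisted sphere bundles, and in all coadjoint orbits outside three families. We also prove packing stability for every closed symplectic manifold, with no rationality assumption.

## 1. Introduction

On $\mathbb C^n$ put $p_j=\pi|\zeta_j|^2$, $\theta_j=\arg\zeta_j/2\pi$, $\lambda_0=\sum p_j\,d\theta_j$ and $\omega_0=d\lambda_0$. Let $E(b_1,\dots,b_n)=\{\sum p_j/b_j\le1\}$, $B(c)=E(c,\dots,c)$ and $\operatorname{Vol}=\int\omega^n/n!$. Finitely many ellipsoids *pack* $M$ if a neighbourhood of their disjoint union embeds symplectically in $M$.

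The width $\mathsf w_k(M)$ is the supremum of the $c$ such that $k$ copies of $B(c)$ pack $M$. The packing number is $\mathsf p_k=k\mathsf w_k^n/\int\omega^n$. The stability number $N_{\rm stab}$ is the least $N$ with $\mathsf p_k=1$ for all $k\ge N$.

### Previous results

Buse and Pinsonnault [BP] computed $\mathsf w_k$ for both $S^2$-bundles over $S^2$. For $S^2(\mu)\times S^2(1)$ with $\mu\ge1$ and $k=2p+1\ge9$, they found
$$\mathsf w_k=\min\{1,\sqrt{2\mu/k},(\mu+p)/k\}.$$
For even $k\ge8$ there are infinitely many obstructions. They recall the open question whether $N_{\rm stab}$ is finite for every closed symplectic manifold.

Finiteness is known for rational symplectic classes (Biran [Bi] in dimension four, Buse–Hind [BH] in general). It is also known for all closed 4-manifolds (Buse–Hind–Opshtein [BHO]) and for compact 4-manifolds with smooth boundary (Edtmair [Ed]). It can fail for open manifolds [CH]. Kähler tori and hyperkähler manifolds of maximal holonomy have only the volume obstruction [EV].

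There were two advances in 2026.

* OpenAI [O1] proved the Siegel–Yao conjecture: for $n\ge3$, balls $B(c_i)$ pack the open ball of capacity $1$ if and only if $\sum c_i^n<1$ and $c_i+c_j<1$ for $i\ne j$.
* OpenAI [O2] proved that multipoint Seshadri constants are eventually maximal. With Ito's explicit threshold [It, Theorem 1.1] and [MP], this gives $N_{\rm stab}\le2^nL^n$ for a very ample polarization $L$ on $X\ne\mathbb{CP}^n$.

### New results

**Theorem 1.** *Let $n\ge3$, let $0<a_1\le\dots\le a_n$ be real, and put $\mathcal V=n!\,a_1\cdots a_n$. Let $M$ be $S^2(a_1)\times\dots\times S^2(a_n)$ or the open polydisc with these areas. Balls $B(c_1),\dots,B(c_k)$ pack $M$ if and only if*
$$\max c_i<a_1\qquad\text{and}\qquad\sum c_i^n<\mathcal V.$$
*Hence $\mathsf w_k=\min\{a_1,(\mathcal V/k)^{1/n}\}$ and $N_{\rm stab}=\lceil\mathcal V/a_1^n\rceil$. For $x\ge1$, the ellipsoid $E(1,\dots,1,x)$ embeds in $M$ if and only if $a_1>1$ and $x<\mathcal V$.*

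This follows from a general criterion. Call an ellipsoid *$a$-thin* if all but at most one of its parameters $b_j$ are less than $a$. For a line bundle $H$ on a connected projective manifold $X$ of complex dimension $n\ge2$, consider the condition
$$H\text{ is globally generated},\qquad H^n>0,\qquad (K_X+(n-1)H)\cdot H^{n-1}\ge0.\tag{$*$}$$
The last inequality says that $n-1$ general sections of $H$ cut out a curve of positive genus.

**Theorem 2.** *Let $(X,H)$ satisfy $(*)$. Let $\omega$ be a Kähler form whose class is a real combination of divisor classes, and suppose that $[\omega]-aH$ is pseudoeffective, where $a>0$. Then any finite collection of $a$-thin ellipsoids of total volume less than $\operatorname{Vol}X$ packs $X\setminus Z$, for any proper closed algebraic subset $Z$.*

In particular $N_{\rm stab}\le L^n$ for any ample polarization $L$ satisfying $(*)$. This removes the factor $2^n$ above, and it is often exact.

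**Corollary 3.** *Suppose in addition that $X$ is covered by rational curves of area $a$, and put $\mathcal V=\int\omega^n$. Balls $B(c_i)$ pack $X\setminus Z$ if and only if $\max c_i<a$ and $\sum c_i^n<\mathcal V$. Thus*
$$\mathsf w_k=\min\{a,(\mathcal V/k)^{1/n}\},\qquad \mathsf p_k=\min\{1,ka^n/\mathcal V\},\qquad N_{\rm stab}=\lceil\mathcal V/a^n\rceil.$$
*For $n\ge3$ this applies to the following manifolds.*

1. *The sphere bundles $\mathbb P(\mathcal O\oplus\mathcal O(j))\to\mathbb{CP}^{n-1}$, with fibres of area $a=1$ and lines of area $\mu>0$ in the section with normal bundle $\mathcal O(-j)$. We require $j=0$ and $\mu\ge2$, or $j\ge1$ and $\mu\ge1$, or $j\ge n/(n-2)$.*
2. *Every coadjoint orbit of a compact connected group, other than $\mathbb{CP}^n$, the quadric and $\mathbb{CP}^1\times\mathbb{CP}^{n-1}$. Here $a$ is the least area of a Schubert curve.*
3. *Smooth hypersurfaces of degree $3\le d\le n$ in $\mathbb{CP}^{n+1}$. For these, $N_{\rm stab}=d$.*

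Call a symplectic manifold of finite volume *$a$-flexible* if it is packed by every finite collection of balls with capacities less than $a$ and smaller total volume.

**Theorem 4.** *Every closed connected symplectic manifold is $a$-flexible for some $a>0$. In particular its stability number is finite.*

To my knowledge these statements are new for $n\ge3$. I do not determine all packing numbers of quadrics, or of $\mathbb{CP}^1\times\mathbb{CP}^{n-1}$ with arbitrary areas. The constant in Theorem 4 is not explicit.

### Method and credit

Section 2 is the mechanism of [O1], which packs toric fibrations over a surface with a handle. We quote its Hamiltonian comparison lemma and prove the version of its surface construction that we need for ellipsoids.

In [O1] the fibrations come from three explicit degenerations adapted to the ball. Our first new step, in Section 3, produces such fibrations of almost full volume from linear systems on any projective manifold. It adapts the Okounkov-body embeddings of Kaveh [Ka] and Witt Nyström [WN], degenerating to a curve instead of a point.

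The second new step, in Section 5, is an induction over the strata of an arrangement of Donaldson divisors. It builds on Opshtein's singular polarizations [Op] and on the volume adjustment in [BHO].

Throughout, $T=\{p\ge0,\ \sum p_j\le1\}$ is the standard simplex, $\mathbb T=\mathbb R/\mathbb Z$, and $d^c\log|\zeta|^2=d\theta$. Hamiltonian fields satisfy $\iota_{X_h}\omega=-dh$.

## 2. Packing over a surface with a handle

Put $m=n-1\ge1$. A *down-closed polytope* is a compact set
$$\Delta=\{p\in\mathbb R^m_{\ge0}:\mu_\nu(p)\le1\text{ for all }\nu\},$$
where the $\mu_\nu$ are finitely many linear forms with nonnegative coefficients. Let $\Delta^\circ$ be the subset where all $\mu_\nu<1$. Put $F=\{\zeta\in\mathbb C^m:p(\zeta)\in\Delta\}$, and regard functions on $\Delta$ as functions on $F$.

**Lemma 5** (Hamiltonian comparison, [O1, §2]). *Let $f$ be continuous and concave on $\Delta$. Suppose that $\int_\Delta f>0$ and that $\inf_{\Delta\setminus\vartheta\Delta}f>0$ for some $0<\vartheta<1$. Then there are a smooth function $K(p)$ and a Hamiltonian diffeomorphism $g$ of $F$ with*
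$$K\circ g<K+f.$$
*The map $g$ is the endpoint of an isotopy preserving $F$ whose Hamiltonians Poisson commute with $\mu_\nu$ near each face $\{\mu_\nu=1\}$, uniformly in time.*

In [O1] the inequality reads $(K-f)\circ q<K$. To get our form, replace $K$ by $-K$ and put $g=q^{-1}$.

Let $\Sigma$ be an oriented surface. A 1-form $\beta$ on $\Sigma\times F$ is *horizontal* if it vanishes on $TF$. It is *toric* if it is also torus invariant; it is then a family of 1-forms $\beta_p$ on $\Sigma$. Put $\Omega_\beta=d(\lambda_0+\beta)$. If locally $\beta=\beta_1ds+\beta_2dt$ with $\{\beta_1,\beta_2\}=0$ on each fibre, then
$$\Omega_\beta^n=n\,d_\Sigma\beta\wedge\omega_0^m.\tag{1}$$
In particular (1) holds for toric forms.

**Proposition 6.** *Let $\Sigma$ be compact and connected, with positive genus and nonempty boundary. Let $\beta$ be toric with $d\beta_p>0$. Suppose that $A(p):=\int_\Sigma d\beta_p>G(p)$ on $\Delta$, where $G$ is positive, continuous and concave. Let $E_i=E(b_{i1},\dots,b_{in})$, $1\le i\le k$, satisfy*
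$$b_{ij}e_j\in\Delta^\circ\quad(j\le m),\qquad\sum\operatorname{Vol}E_i<\int_\Delta G.$$
*Then the $E_i$ pack the interior of $(\Sigma\times F,\Omega_\beta)$.*

*Proof.* The function $h_i=b_{in}(1-\sum_{j\le m}p_j/b_{ij})_+$ is convex, is supported in $\Delta^\circ$, and has integral $\operatorname{Vol}E_i$. Apply Lemma 5 to $f=G-\sum h_i$ to obtain $K$ and $g$.

Choose $\kappa>0$ with $A>G+(k+4)\kappa$, and smooth functions $\tilde h_i(p)$ with $h_i<\tilde h_i<h_i+\kappa$. For $0\le\tau\le1$ put
$$h_i^\tau=(1-\tau)\kappa+\tau\tilde h_i,\qquad B_\tau=A-\sum h_i^\tau-4\kappa.$$
Then
$$B_\tau+\tau(K-K\circ g)>0,\tag{2}$$
because the left side is affine in $\tau$ and positive at $\tau=0$ and $\tau=1$.

In the interior of $\Sigma$ choose a nonseparating annulus $\mathcal A=[-1,2]_s\times\mathbb T_t$, oriented by $ds\wedge dt$. Choose also $k$ disjoint closed discs $\mathbb D_i$ away from it. We construct horizontal forms $\beta^\tau$ that equal $\beta$ near $\partial\Sigma$.

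*On the annulus.* Parametrize the isotopy so that $g_s=\mathrm{id}$ for $s\le-3/4$ and $g_s=g$ for $s\ge-1/4$. Let $\mathcal H_s$ be its Hamiltonian and put $e=\mathcal H_s\circ g_s$. The map $\Psi(s,t,\zeta)=(s,t,g_s\zeta)$ satisfies $\Psi^*\omega_0=\omega_0+d(e\,ds)$. Take a smooth nondecreasing $\chi(s)$, equal to $0$ for $s\le1/4$ and to $1$ for $s\ge3/4$. Set
$$\beta^\tau=e\,ds+\bigl[\kappa s+(1-\chi)\,\tau K\circ g_s+\chi\,(\tau K+B_\tau)\bigr]dt.$$
For $s\le0$ we have $\Omega_{\beta^\tau}=\Psi^*\Omega_{(\kappa s+\tau K)dt}$, which is symplectic. For $s\ge0$ we have $e=0$, and the $s$-derivative of the bracket is
$$\kappa+\chi'\,(B_\tau+\tau K-\tau K\circ g).$$
This is positive by (2), so the form is symplectic by (1). Near $\partial\mathcal A$ the form $\beta^\tau$ is toric, and $\int_{\partial\mathcal A}\beta^\tau_p=3\kappa+B_\tau(p)$.

*On the discs.* Identify $\mathbb D_i$ with $\{\pi|u|^2\le1\}$ and set $\beta^\tau=h_i^\tau(p)\,\pi|u|^2d\theta_u$.

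*On the rest.* The remaining surface $\Sigma'$ is connected. The formulas above prescribe toric forms with positive differential near $\partial\Sigma'$. Their boundary integral is
$$A-(3\kappa+B_\tau)-\sum h_i^\tau=\kappa>0.$$
Extend them to toric forms $\tilde\beta^\tau$ over $\Sigma'$. Choose area forms of total area $\kappa$, depending smoothly on the parameters, that agree with $d\tilde\beta^\tau_p$ on a thin collar. The differences have compact support and integral zero. They therefore have compactly supported primitives, given by a fixed linear operator. Adding these to $\tilde\beta^\tau$ defines toric forms $\beta^\tau$ with $d\beta_p^\tau>0$ on $\Sigma'$.

At $\tau=0$ we have $\beta^0=e\,ds+\beta'$, where $\beta'$ is toric and $d\beta'_p>0$. On the support of $e$ we have $\beta'=\kappa s\,dt$. So, by (1), the linear paths from $\beta$ to $\beta'$ and from $\beta'$ to $\beta^0$ give symplectic forms. We now have a path of symplectic forms from $\Omega_\beta$ to $\Omega_{\beta^1}$.

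Its Moser field $\xi$, defined by $\iota_\xi\Omega=-\dot\beta$, vanishes near $\partial\Sigma\times F$. Near $\{\mu_\nu=1\}$, all our horizontal forms are invariant under the flow of $X_{\mu_\nu}$. There $\iota_{X_{\mu_\nu}}\Omega=-d\mu_\nu$, and hence $d\mu_\nu(\xi)=-\dot\beta(X_{\mu_\nu})=0$. The Moser flow thus preserves $\Sigma\times F$ and identifies $\Omega_\beta$ with $\Omega_{\beta^1}$.

Finally, $(u,\zeta)\mapsto(\zeta,\tilde h_i(p)^{1/2}u)$ identifies $(\mathbb D_i\times F,\Omega_{\beta^1})$ with the domain $\{p\in\Delta,\ p_n\le\tilde h_i(p)\}$ in $\mathbb C^n$. Its interior contains $E_i$. ∎

## 3. Fibrations from linear systems

**Proposition 7.** *Let $(X,H)$ satisfy $(*)$. Let $U\subset X$ be nonempty and Zariski open, and let $\varphi$ be smooth and strictly plurisubharmonic on $U$. Let $q,\ell\ge1$ be integers, and let $V$ be a finite-dimensional space of regular functions on $U$ such that:*

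1. *$|s|^2e^{-q\varphi}$ tends to $0$ at infinity in $U$, for each $s\in V$;*
2. *$V$ has no base points in $U$ and immerses $U$ in projective space;*
3. *there is a nonzero rational section $\sigma$ of $-\ell H$ with $\sigma t_1\cdots t_\ell\in V$ for all $t_i\in H^0(X,H)$.*

*Then any finite collection of $(\ell/q)$-thin ellipsoids $E_i$ with*
$$\sum\operatorname{Vol}E_i<(1+n/\ell)^{-n}q^{-n}\dim V$$
*packs $(U,dd^c\varphi)$.*

*Proof.* Order the parameters of each $E_i$ so that $b_{ij}<\ell/q$ for $j\le m=n-1$.

**Step 1. A curve and a polytope.** Choose general sections $t_0,\dots,t_n$ of $H$, and put $x_j=t_j/t_0$ and $s_0=\sigma t_0^\ell$. Then $s_0x^\nu\in V$ whenever $|\nu|\le\ell$.

Since $H^n>0$, the rational map $x=(x_1,\dots,x_n)$ is dominant. So there is a Zariski open set $U_0\subset U$, on which $s_0$ has no zeros, such that $x|_{U_0}$ is a finite unramified covering of an open subset of $\mathbb C^n$. The derivations $\partial/\partial x_j$ act on regular functions on $U_0$. By Bertini, adjunction and $(*)$, the general fibre of $(x_1,\dots,x_m)$ in $U_0$ is a smooth connected punctured curve of positive genus.

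Fix $\gamma\in\mathbb R^m_{>0}$ with rationally independent entries. Order the exponents $\nu=(\alpha,l)\in\mathbb N^m\times\mathbb N$ first by $\gamma\cdot\alpha$ and then by $l$. This is a well-order compatible with addition.

For $y\in U_0$, let $S$ be the set of least exponents in the Taylor series of nonzero elements of $V$, in the coordinates $x-x(y)$. Then $|S|=\dim V$, and $S$ contains every $\nu$ with $|\nu|\le\ell$.

We claim that for very general $y$ the set $S$ is down-closed, that is, $\nu\notin S$ implies $\nu+e_j\notin S$. Let $\mathbf s$ be the vector formed by a basis of $V$. Then $\nu\notin S$ exactly when $\partial^\nu\mathbf s(y)$ lies in the span of the $\partial^{\nu'}\mathbf s(y)$ with $\nu'<\nu$. Choose $y$ outside the zero sets of the countably many nonzero minors of the matrix $(\partial^\nu\mathbf s)_\nu$. The condition is then equivalent to a finite relation
$$\partial^\nu\mathbf s=\sum_{\nu'<\nu}c_{\nu'}\,\partial^{\nu'}\mathbf s,\qquad c_{\nu'}\in\mathbb C(X).$$
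Differentiating this relation proves the claim.

Fix such a $y$ on a general fibre $C$, and translate so that $x(y)=0$. The polytope $P=q^{-1}\operatorname{conv}S$ is down-closed and contains $(\ell/q)T$. The unit cubes $\nu+[0,1]^n$, $\nu\in S$, lie in
$$\operatorname{conv}S+nT\subset(1+n/\ell)\operatorname{conv}S.$$
Therefore $\operatorname{vol}P>\sum\operatorname{Vol}E_i$. Write
$$P=\{(p,t):p\in\Pi,\ 0\le t\le G_0(p)\}.$$
Here $\Pi\subset\mathbb R^m$ is a down-closed polytope, and $b_{ij}e_j\in\Pi^\circ$ for $j\le m$. The function $G_0$ is continuous and concave, and it is positive on $\Pi^\circ$.

**Step 2. A limiting Kähler form.** Choose a basis $(s_\nu)_{\nu\in S}$ of $V$ in which $s_\nu$ has least exponent $\nu$, taking $s_\nu=s_0x^\nu$ for $|\nu|\le1$. Expand along $C$ in powers of $w=(x_1,\dots,x_m)$, keeping $x_n$ fixed. By the identity theorem on $C$,
$$s_{(\alpha,l)}=f_{(\alpha,l)}\,w^\alpha+\bigl(\text{terms in }w^{\alpha'}\text{ with }\gamma\cdot\alpha'>\gamma\cdot\alpha\bigr).$$
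The coefficient $f_{(\alpha,l)}$ is regular on $C$ and vanishes to order exactly $l$ at $y$. Delete from $C$ the finitely many zeros of the functions $f_{(\alpha,0)}$; this does not delete $y$. On $C\times\mathbb C^m$ define
$$\Phi(z,w)=\frac1q\log\sum_{\nu=(\alpha,l)\in S}|f_\nu(z)\,w^\alpha|^2.$$
The functions in this sum include $s_0$, $s_0w_1,\dots,s_0w_m$ and $s_0x_n$. So $\Phi$ is smooth and strictly plurisubharmonic.

**Step 3. Compact subsets of $(C\times\mathbb C^m,dd^c\Phi)$ embed in $(U,dd^c\varphi)$.** Let $N$ be the product of a relatively compact open subset of $C$ and a centred ball, chosen to contain the given compact set. For small $\varepsilon>0$, lift the map
$$(z,w)\mapsto(\varepsilon^{\gamma_1}w_1,\dots,\varepsilon^{\gamma_m}w_m,x_n(z))$$
through the covering $x$, sending $(z,0)$ to $z$. This gives a holomorphic open embedding $j_\varepsilon:N\to U_0$ with relatively compact image. It is injective by uniqueness of path lifting. Put
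$$\varphi_\varepsilon=\frac1q\log\sum_{\nu=(\alpha,l)\in S}\varepsilon^{-2\gamma\cdot\alpha}|s_\nu|^2.$$
By hypothesis 2, this function is smooth and strictly plurisubharmonic on $U$.

By the Cauchy estimates, $j_\varepsilon^*\varphi_\varepsilon\to\Phi$ smoothly on compact subsets of $N$. The Moser field for the primitive $d^c(j_\varepsilon^*\varphi_\varepsilon-\Phi)$ therefore tends to zero. So for small $\varepsilon$, a neighbourhood of our compact set embeds in $(j_\varepsilon(N),dd^c\varphi_\varepsilon)$.

By hypothesis 1, $\varphi_\varepsilon-\varphi\to-\infty$ at infinity. Let $\tilde\varphi$ be the regularized maximum of $\varphi$ and $\varphi_\varepsilon+c$, for a large constant $c$. It is smooth and strictly plurisubharmonic. It equals $\varphi_\varepsilon+c$ on $j_\varepsilon(N)$ and equals $\varphi$ outside a compact set. Moser's argument with compact support gives $(U,dd^c\tilde\varphi)\cong(U,dd^c\varphi)$, which completes the step.

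**Step 4. The limit is a toric fibration.** Put
$$\Phi_j=\partial\Phi/\partial(|w_j|^2)>0,\qquad\zeta_j=(\Phi_j/\pi)^{1/2}w_j,\qquad p_j=|w_j|^2\Phi_j.$$
Then $d^c\Phi=\lambda_0+\beta$, where $\beta=d^c_z\Phi$ is toric.

On each fibre, $w\mapsto\zeta$ pulls $\omega_0$ back to a Kähler form, so it is a local diffeomorphism. It is a bijection onto $\{\zeta:p(\zeta)\in\Pi^\circ\}$. This follows by applying a standard fact on each coordinate stratum: for $c_\alpha>0$ and affinely spanning exponents $\alpha$, the gradient of $\eta\mapsto\log\sum c_\alpha e^{\alpha\cdot\eta}$ is a diffeomorphism onto the interior of their convex hull [Ful, §4.2].

Thus $dd^c\Phi=\Omega_\beta$ on $C\times\{p\in\Pi^\circ\}$, and (1) shows that $d\beta_p>0$.

**Step 5. The area estimate.** We show that
$$\int_Cd\beta_p\ge G_0(p)\qquad(p\in\Pi^\circ).\tag{3}$$
Fix $p$, and let $w(z)\in\mathbb R^m_{\ge0}$ be the point over $z$ with moment $p$. Put
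$$u(z)=\Phi(z,w(z))-\sum_{p_j>0}p_j\log|w_j(z)|^2.$$
The terms of $du$ involving $dw(z)$ cancel, so $d^cu=\beta_p$.

Write $q\,(p,G_0(p))=\sum c_\nu\nu$ as a convex combination of points of $S$, keeping only the terms with $c_\nu>0$. For these terms, $\alpha_j=0$ whenever $p_j=0$. Averaging the inequalities $q\Phi\ge\log|f_\nu w^\alpha|^2$ with weights $c_\nu$ gives
$$u\ge v:=\frac1q\sum c_\nu\log|f_\nu|^2.$$
The positive measure $dd^cv$ on $C$ has an atom of mass $G_0(p)$ at $y$.

At each puncture take a local coordinate $\xi$. Let $\bar u(t)$ and $\bar v(t)$ be the means of $u$ and $v$ over the circle $-\log|\xi|^2=t$. For large $t$, the function $\bar u$ is convex, $\bar v$ is affine, and $\bar u\ge\bar v$. Hence $\lim\bar u'\ge\bar v'$. These derivatives are the boundary integrals of $d^cu$ and $d^cv$. Summing over the punctures and applying Stokes' theorem gives $\int_Cdd^cu\ge\int_Cdd^cv$, which proves (3).

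**Step 6. Conclusion.** Put $\Delta=\vartheta\Pi$ and $G=\vartheta G_0|_\Delta$. Take $\vartheta<1$ so close to $1$ that $b_{ij}e_j\in\Delta^\circ$ for $j\le m$ and $\int_\Delta G>\sum\operatorname{Vol}E_i$.

Exhaust $C$ by complements $\Sigma$ of small discs around the punctures. The continuous functions $\int_\Sigma d\beta_p$ increase to a limit that exceeds $G$, by (3). By compactness of $\Delta$, one of them exceeds $G$ everywhere. Now apply Proposition 6 and then Step 3. ∎

## 4. Projective manifolds

**Proof of Theorem 2.** Choose a rational $0<a'<a$ for which the ellipsoids are $a'$-thin. The class
$$[\omega]-a'H=([\omega]-aH)+(a-a')H$$
is big. Since the Kähler cone is open, we can write $[\omega]=\sum r_j[D_j]$ with $r_j>0$ and with effective ample divisors $D_j$ whose union contains $Z$.

Let $U=X\setminus\bigcup D_j$, and let $\sigma_j$ be a section defining $D_j$. By the Poincaré–Lelong formula and the $dd^c$-lemma, $\omega|_U=dd^c\varphi$, where $\varphi+\sum r_j\log\|\sigma_j\|^2$ is smooth on $X$.

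Choose rational $0<r_j'<r_j$ and put $D'=\sum r_j'D_j$. If the $r_j'$ are close enough to the $r_j$, then $D'-a'H$ is big and $(D')^n/n!$ exceeds the total volume of the ellipsoids.

For large divisible $q$, put $\ell=qa'$ and $V=H^0(X,qD')$, viewed as a space of functions on $U$. Hypothesis 1 of Proposition 7 holds because $r_j'<r_j$. Hypothesis 2 holds because $qD'$ is very ample. Hypothesis 3 holds because $qD'-\ell H$ has a nonzero section. Since $q^{-n}\dim V\to(D')^n/n!$, the proposition applies for large $q$. ∎

**Proof of Corollary 3.** Sufficiency is Theorem 2. For necessity, the Gromov width of a uniruled projective Kähler manifold is at most the area of any minimal rational curve [BC, Theorem 1.1]. A covering family of least area is minimal, so the width is at most $a$. Both inequalities are strict because any packing extends to slightly larger balls. It remains to check the examples.

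(1) Let $\xi$ be the globally generated tautological class and $h$ the hyperplane class of the base. Then $[\omega]=\xi+\mu h$ and $K_X=-2\xi+(j-n)h$.

* If $j=0$ and $\mu\ge2$, take $H=\xi+2h$. Then $K_X+(n-1)H=(n-3)\xi+(n-2)h$ is nef.
* If $j\ge1$ and $\mu\ge1$, take $H=\xi+h$. Then $K_X+(n-1)H=(n-3)\xi+(j-1)h$ is nef.
* If $j\ge n/(n-2)$, take $H=\xi$. Then $H^n=j^{n-1}$, and the last number in $(*)$ is $j^{n-2}((n-2)j-n)\ge0$.

In each case $[\omega]-H$ is nef.

(2) The orbit is a flag manifold. Its Picard group has a basis of globally generated bundles $L_j$ dual to the Schubert curves. Write $[\omega]=\sum a_jL_j$, and take $H=\sum L_j$ and $a=\min a_j$. The translates of any Schubert curve cover $X$.

The bundle $H$ is ample, so $(*)$ fails only if its sectional genus is zero. For $n\ge3$ this forces $X$ to be a projective space, a quadric, or a projective bundle over $\mathbb{CP}^1$ [Fuj, (5.10), (12.1)]. Such a bundle is homogeneous only if it is a product.

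(3) For the hyperplane class $H$ we have $K_X+(n-1)H=(d-3)H$, and $X$ is covered by lines when $d\le n$. ∎

**Proof of Theorem 1.** On $(\mathbb{CP}^1)^n$ take $H=\mathcal O(1,\dots,1)$ and $a=a_1$. Then $K_X+(n-1)H=(n-3)H$, and $[\omega]-aH$ is nef. The open polydisc is the complement of the divisors at infinity. Corollary 3 gives the statement on balls.

The ellipsoid $E(1,\dots,1,x)$ contains $B(1)$ and has volume $x/n!$, so the stated conditions are necessary. They are sufficient by Theorem 2. ∎

**Remark.** Theorem 2 contains the existence statement of [O1]. Let $c_1$ be the largest capacity. If $c_1<1/2$, use $\mathbb{CP}^n$ with $H=2h$ and $a=1/2$. Otherwise use its blow-up with $[\omega]=h-c_1E$, $H=2h-E$ and $a=1-c_1$. Take $Z$ to be the hyperplane at infinity, together with $E$ in the second case.

We need one more consequence of Proposition 7.

**Lemma 8.** *Let $n\ge2$, and let $Q\subset\mathbb R^n$ be the interior of a convex polytope. If $Q$ contains a translate of $3aT$, then $(Q\times\mathbb T^n,\sum dp_j\wedge d\theta_j)$ is $a$-flexible.*

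*Proof.* On $U=(\mathbb C^*)^n\subset\mathbb{CP}^n$ put $\varphi=\log\sum_v\prod_j|z_j|^{2v_j}$, summing over the vertices $v$ of $\overline Q$. As in Step 4, $(U,dd^c\varphi)\cong Q\times\mathbb T^n$. The bundle $H=\mathcal O(3)$ satisfies $(*)$.

Let $V$ be spanned by the monomials with exponents in $qQ\cap\mathbb Z^n$. Put $\ell=qa'$, where $a'<a$ is rational and exceeds the given capacities. Hypothesis 1 of Proposition 7 holds because $Q$ is open. For large divisible $q$, the set $qQ$ contains a lattice translate of $3\ell T$, which gives hypotheses 2 and 3. Finally, $q^{-n}\dim V\to\operatorname{vol}Q$. ∎

## 5. Proof of Theorem 4

Let $(M,\omega)$ be closed and connected. Surfaces are handled by Moser's theorem, so assume $n\ge2$. We will fill $M$ by finitely many pieces as in Lemma 8, whose volumes can be adjusted.

### 5.1. An arrangement of divisors

A *crossing divisor* is a collection $D_1,\dots,D_N$ of closed symplectic submanifolds of codimension two with the following property. Every intersection $D_I=\bigcap_{i\in I}D_i$ is transverse and symplectic, and its symplectic orientation is its intersection orientation. Put $D_\emptyset=M$. We use two known results.

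**(R) Regularization** ([Mc, §5], [TMZ, Theorem 2.13]; see [BSV, §4] for this formulation). After an ambient isotopy through crossing divisors, there are tubular neighbourhoods $U_j\supset D_j$ and proper smooth functions $p_j:U_j\to[0,R)$ with $p_j^{-1}(0)=D_j$. Each $p_j$ generates a $\mathbb T$-action that is free off $D_j$, and $\{p_i,p_j\}=0$ on $U_i\cap U_j$.

**(D) Donaldson divisors relative to submanifolds** ([Do], [Au], [Mo]). Let $\omega'$ be an integral symplectic form with compatible almost complex structure $J'$ and prequantum bundle $L$. Any asymptotically holomorphic sequence of sections of $L^q$ can be made uniformly transverse to zero along a given closed submanifold $Y$, by an arbitrarily small asymptotically holomorphic perturbation. Since uniform transversality is open, finitely many $Y$ can be treated at once.

If $Y$ is $J'$-complex, then for large $q$ the zero set in $Y$ has oriented tangent spaces $O(q^{-1/2})$-close to complex ones. It is connected if $Y$ is connected of real dimension at least four, by the Lefschetz theorem in [Do] and [Au].

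We also need to average near the divisors. Let $\partial_j$ generate the $j$-th action $\psi^j_t$. Let $\eta$ be either a closed form, or a primitive of $\omega$ off the divisors. On $U_j$ we have $\mathcal L_{\partial_j}\eta=d\eta_j$, where $\eta_j=\iota_{\partial_j}\eta$ in the first case and $\eta_j=\eta(\partial_j)-p_j$ in the second. For a cutoff $\chi$ equal to $1$ on $[0,R/2]$ and vanishing near $R$, replace $\eta$ by
$$\eta+d\Bigl(\chi(p_j)\int_0^1(1-t)(\psi_t^j)^*\eta_j\,dt\Bigr).\tag{4}$$
On $\{p_j<R/2\}$ this is the average of $\eta$ under the $j$-th action. The actions commute, so (4) preserves any invariance already obtained near the other divisors. Doing this for each $j$ makes $\eta$ invariant near every $D_j$. Riemannian metrics can be treated likewise, using convex combinations.

**Lemma 9.** *There is a crossing divisor as in (R), with $N\ge n$, such that:*

* *$D_I$ is nonempty for $|I|\le n$ and connected for $|I|<n$;*
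* *whenever $|I|<n$, we can write $[\omega]=\sum_{j\notin I}r_j\operatorname{PD}[D_j]$ with all $r_j>0$.*

*Proof.* Let $v_1,\dots,v_N$ list the vectors of a basis of $H^2(M;\mathbb R)$ and their negatives, each repeated $n$ times. After deleting fewer than $n$ of them, the rest span $H^2$ and satisfy a linear relation with all coefficients positive. This remains true for all sufficiently small perturbations $v_j'$.

Suppose that $D_1,\dots,D_{j-1}$ have been constructed and regularized. Choose a metric, and closed forms representing a basis of $H^2$, that are invariant near these divisors. Using these forms, perturb $\omega$ to a symplectic form $\omega_j$ that is invariant near the divisors and has rational class $[\omega]+\varepsilon_jv_j'$. Here $v_j'$ is close to $v_j$, and $\varepsilon_j>0$ is as small as we wish.

Let $J_j$ be the $\omega_j$-compatible structure obtained from the metric by polar decomposition. It is invariant near the divisors. The divisors are fixed sets of the actions, so all existing $D_I$ are $J_j$-complex. For small $\varepsilon_j$, the form $\omega$ tames $J_j$.

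Apply (D) to an integral multiple of $\omega_j$ and to all existing $D_I$, including $M$. Let $D_j$ be the zero set for large $q$. The new intersections are nearly $J_j$-complex, so they are $\omega$-symplectic with the correct orientations. Those of positive dimension are connected. Apply (R) and continue.

Each $\operatorname{PD}[D_j]$ is a positive multiple of $[\omega_j]$. For small $\varepsilon_j$, any product of $n$ of these classes is positive, which gives nonemptiness. Finally, a positive relation $\sum_{j\notin I}t_jv_j'=0$ gives
$$\sum_{j\notin I}\frac{t_j}{\varepsilon_j}[\omega_j]=\Bigl(\sum_{j\notin I}\frac{t_j}{\varepsilon_j}\Bigr)[\omega].\qquad∎$$

### 5.2. Liouville forms on the strata

Fix this arrangement. A *vertex* is a point $x\in D_{I(x)}$ with $|I(x)|=n$. The equivariant Darboux theorem gives a chart at $x$ in which $p_j=\pi|\zeta_j|^2$ for $j\in I(x)$. Shrink $R$ so that the polydiscs $P_x=\{p_j<R,\ j\in I(x)\}$ lie in these charts, are disjoint, and miss $U_j$ for $j\notin I(x)$.

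Let $Y=D_I$ have dimension $2m\ge4$. Put $Y_j=Y\cap D_j$ for $j\notin I$, and $Y^\circ=Y\setminus\bigcup Y_j$. Fix weights $r_j$ for $I$ as in Lemma 9. After shrinking $R$, so that in particular $R<\min r_j$, there is a primitive $\lambda$ of $\omega$ on $Y^\circ$ with
$$\lambda(\partial_j)=p_j-r_j\ \text{ on }U_j\cap Y^\circ,\qquad
\lambda=\sum_{j\in I(x)\setminus I}(p_j-r_j)\,d\theta_j\ \text{ on }P_x\cap Y^\circ.\tag{5}$$

To construct it, take a unitary connection on the line bundle dual to $Y_j$ and a section vanishing transversely along $Y_j$. These give a 1-form $\alpha_j$ on $Y\setminus Y_j$. Its integral over small meridians tends to $1$, and $-d\alpha_j$ extends to a smooth form representing $\operatorname{PD}[Y_j]$. Thus $\omega+\sum r_jd\alpha_j=d\alpha$ for a smooth form $\alpha$ on $Y$.

Start with $\lambda=\alpha-\sum r_j\alpha_j$ and apply (4). Invariance makes $\lambda(\partial_j)-p_j$ constant near $Y_j$, and the meridian integral shows that the constant is $-r_j$. In each $P_x$, the form $\lambda$ now differs from the required one by $dh$ for a function $h$ of the $p_j$. Subtract $d(\chi h)$, where $\chi$ is an invariant cutoff equal to $1$ near $x$, and shrink $R$ again. This gives (5).

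There are finitely many strata, so we can fix one $R$ that works for all of them.

### 5.3. Distributing balls among pieces

**Lemma 10.** *Let $W$ have dimension $2m$ and volume $v_1+\dots+v_L$, and let $a,\eta>0$. Suppose that for every vector $v'$ with the same sum and with $|v_i'-v_i|<\eta$, and for every $\varepsilon>0$, the manifold $W$ contains disjoint $a$-flexible open sets of volumes greater than $v_i'-\varepsilon$. Then $W$ is $a'$-flexible whenever $a'\le a$ and $(a')^m/m!<\eta/4$.*

*Proof.* Given the balls, add further ones of capacity less than $a'$ until the unused volume $\delta$ satisfies $0<\delta<\eta/4$. Cut the list into $L$ consecutive groups, so that the first $i$ groups have total volume within $\eta/4$ of $v_1+\dots+v_i$ for each $i$. Let $v_i'$ be the volume of the $i$-th group plus $\delta/L$. Then $|v_i'-v_i|<\eta$. Take $\varepsilon<\delta/L$ and pack each group into its own set. ∎

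### 5.4. The induction

Let $b=(b_{x,j})$ be a collection of numbers in $(0,R)$, indexed by vertices $x$ and $j\in I(x)$. Define the corner ellipsoids
$$E_x(b)=\Bigl\{\sum_{j\in I(x)}p_j/b_{x,j}\le1\Bigr\}\subset P_x.$$
For a stratum $Y=D_I$ of positive dimension, put
$$Y(b)=Y\setminus\Bigl(\bigcup_{j\notin I}D_j\cup\bigcup_xE_x(b)\Bigr).$$

**Proposition 11.** *For each such $Y$ and each $0<\rho<R$, there is $a>0$ such that $Y(b)$ is $a$-flexible whenever all $b_{x,j}\le\rho$.*

Theorem 4 follows by taking $Y=M$, since $\operatorname{Vol}M(b)\to\operatorname{Vol}M$ as $b\to0$.

*Proof.* We induct on $m=\frac12\dim Y$. If $m=1$, then $Y(b)$ is a connected surface, and any discs of smaller total area pack it.

Let $m\ge2$. From now on $x$ ranges over the vertices in $Y$, and indices $j,l$ lie outside $I$. At a vertex $x$ they range over $I(x)\setminus I$.

Fix $\rho<\rho_1<\rho_2<\rho_3<R$, and let $b'$ be an auxiliary collection with entries in $(\rho_1,\rho_3)$. By induction there is $a_0>0$ such that all the $Y_j(b')$ are $a_0$-flexible.

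*Volumes.* Our pieces will be cones over balls in the $Y_j(b')$, together with one toric piece at each vertex. Put
$$t_{x,j}=\frac{r_j}{m!}\prod_{l\ne j}b'_{x,l},$$
$$v_j=\frac{r_j}m\operatorname{Vol}Y_j(b')=\frac{r_j}m\operatorname{Vol}Y_j-\sum_{x\in Y_j}t_{x,j},\qquad
v_x=\sum_jt_{x,j}-\frac1{m!}\prod_jb_{x,j}.$$
Since $\operatorname{Vol}Y=\frac1m\sum r_j\operatorname{Vol}Y_j$, we have
$$\sum v_j+\sum v_x=\operatorname{Vol}Y(b).$$

For $m\ge2$, the map $(b'_{x,j})_j\mapsto(t_{x,j})_j$ is a local diffeomorphism, as one sees by taking logarithms. Increasing $t_{x,j}$ transfers volume from $v_j$ to $v_x$. The graph joining $x$ to $j$ when $x\in Y_j$ is connected, because any two of the $Y_j$ share a vertex by Lemma 9. So by varying $b'$ near the constant collection $\rho_2$, we can change $(v_j,v_x)$ by any sufficiently small vector of sum zero. The size allowed does not depend on $b$.

Fix $L$ so large that a $(2m-2)$-ball of volume $2\operatorname{Vol}(Y_j)/L$ has capacity less than $a_0$, for every $j$. Form the reference vector consisting of the $v_x$ and of $L$ copies of each $v_j/L$, all evaluated at $b'\equiv\rho_2$.

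There is then $\eta>0$, independent of $b$, with the following property. For any vector $(v_x',v'_{j,i})$ within $\eta$ of the reference vector and with the same sum, we can choose $b'$ so that
$$v_x=v_x',\qquad v_j=\sum_{i=1}^Lv'_{j,i}.$$
We may also assume that each $v'_{j,i}$ lies between half and twice its reference value.

Pack $Y_j(b')$ by balls $B_{j,1},\dots,B_{j,L}$ of volumes slightly less than $mv'_{j,i}/r_j$. This is possible by $a_0$-flexibility. The capacities of these balls are bounded above and below by positive constants.

*The flow.* Define the vector field $\Xi$ on $Y^\circ$ by $\iota_\Xi\omega=\lambda$. By (5),
$$\Xi p_j=p_j-r_j<0\quad\text{on }U_j\cap Y^\circ.$$
So the flow $\phi_s$ of $\Xi$ for time $\log s$ moves away from the divisors and is defined for all $0<s\le1$. It satisfies $\phi_s^*\lambda=s\lambda$.

For small $\delta>0$ put
$$S_\delta=\{\min_jp_j/r_j=\delta\}\subset Y^\circ,$$
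where the minimum is over those $p_j$ that are defined at the point. This minimum is strictly monotone along the flow wherever it is small. So each orbit meets $S_\delta$ at most once, and $(y,s)\mapsto\phi_s(y)$ is injective on $S_\delta\times(0,1]$. In particular, disjoint subsets of $S_\delta$ sweep out disjoint subsets of $Y^\circ$.

All the $p_j$ decrease along $\Xi$ in a corner chart. Hence
$$\phi_s(y)\in E_x(b)\ \Longrightarrow\ \phi_{s'}(y)\in E_x(b)\quad\text{for }s\le s'\le1.\tag{6}$$

*Pieces over balls.* Let $B=B_{j,i}$. By the equivariant symplectic neighbourhood theorem, $Y$ is a product near $B$, with $p_j$ the moment map of the normal disc. For small $\delta$, the sets $B\times\{p_j=\delta r_j\}$ lie in $S_\delta$. They are disjoint from each other and from all $E_x(b')$.

On such a set, (5) gives
$$\lambda=\lambda_0-(1-\delta)r_j\,d\theta+dh$$
for a function $h$ on $B$. Changing the angle coordinate, we get $\lambda=\lambda_0+(1-\delta)r_j\,d\theta'$. On the region swept out, $\lambda$ is $s$ times this form.

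So this region contains $Q\times\mathbb T^m$, where $Q$ is the open cone of height $(1-\delta)r_j$ over the moment simplex of $B$. Its volume is $(1-\delta)r_j\operatorname{Vol}(B)/m$, which is as close to $v'_{j,i}$ as we wish. By (6), this piece lies in $Y(b)$.

*Pieces at vertices.* In the moment coordinates at $x$, put $\mathbf r=(r_j)\in\mathbb R^m$ and
$$\Gamma_\delta=\Bigl\{p_j\ge\delta r_j\text{ for all }j,\ \ \sum p_j/b'_{x,j}\le1\Bigr\}.$$
The set $S_\delta\cap E_x(b')$ lies over the facets $\{p_j=\delta r_j\}$ of this simplex. Since $r_j>b'_{x,j}$, the segments from these facets to $\mathbf r$ sweep out $\operatorname{conv}(\Gamma_\delta,\mathbf r)$.

Consider the model $\mathbb R^m\times\mathbb T^m$ with primitive $\sum(p_j-r_j)d\theta_j$. Its flow is $(p,\theta)\mapsto(\mathbf r+s(p-\mathbf r),\theta)$. By (5), the chart intertwines this flow with $\phi_s$. Extending the chart along the two flows gives a symplectic embedding
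$$\operatorname{int}\operatorname{conv}(\Gamma_\delta,\mathbf r)\times\mathbb T^m\hookrightarrow Y^\circ.$$
By (6), it maps $Q_x\times\mathbb T^m$ into $Y(b)$, where
$$Q_x=\operatorname{int}\operatorname{conv}(\Gamma_\delta,\mathbf r)\cap\Bigl\{\sum p_j/b_{x,j}>1\Bigr\}.$$
The set $Q_x$ is the interior of a convex polytope. The cone from $\mathbf r$ over the $j$-th coordinate facet of $\Gamma_0$ has volume $t_{x,j}$. Hence $\operatorname{vol}Q_x\to v_x'$ as $\delta\to0$. For small $\delta$, the set $Q_x$ contains a fixed closed simplex in $\{p>0,\ \rho<\sum p_j<\rho_1\}$.

*Conclusion.* All the pieces are disjoint, since they are swept out from disjoint subsets of $S_\delta$. Each moment polytope contains a translate of $3aT$, for some $a>0$ independent of $b$, of $v'$ and of the small errors. By Lemma 8, every piece is $a$-flexible. Lemma 10 now shows that $Y(b)$ is $a'$-flexible, with $a'$ independent of $b$. ∎
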